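\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dg}{\hat{\mathfrak{g}}}
\newcommand{\dG}{\hat{G}_{\mathrm{ad}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
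\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\BM}{BM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{On the residual spectrum supported on a Borel subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a global field. We prove that a residual representation with cuspidal support on a Borel subgroup comes from a discrete Arthur parameter. Arbitrary ramification is allowed at the finite places. Over a number field we assume that the representation is spherical at infinity.

For unramified data we determine the spherical residual spectrum exactly. Zeros of Hecke $L$-functions affect it only when they lie at $1/2$, and then through an Euler class on a Springer fibre. It follows that the normalized pseudo-Eisenstein series of De Martino, Heiermann and Opdam span the spherical spectrum when there are no central zeros. They do not span it in general, not even for split $E_8$.
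\end{abstract}

\maketitle

\section{Statement of the results}

\subsection{Groups and roots}
Let $F$ be a global field, with ad\`ele ring $\A$ and Weil group $W_F$. Let $G$ be a connected quasi-split reductive $F$-group, $T\subset B$ a Borel pair over $F$, and $W$ the relative Weyl group. Fix a maximal compact subgroup $K=\prod_vK_v$ of $G(\A)$ in good position with respect to $T$. Its Archimedean part $K_\infty$ is trivial if $F$ is a function field.

Let $\dG$ be the adjoint quotient of the dual group, $\dg$ its Lie algebra and $\langle\ ,\ \rangle$ the Killing form. Let $\ft$ be the space of Galois invariants in the standard Cartan subalgebra of $\dg$, and $\fa$ its real form. Each $t\in\ft$ defines a character $|\cdot|^t$ of $T(F)\backslash T(\A)$. A \emph{root} is a nonzero weight $\gamma$ of $\ft$ on $\dg$, and $\dg[\gamma]$ is its weight space. The roots cut $\fa$ into chambers. We use one letter for a chamber and for a point of it, and $x_0$ is the chamber of $B$.

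For a $\ft$-module $V$ and $y\in\fa$, let $V^{y>0}$ be the sum of the weight spaces that are positive on $y$, and similarly for other inequalities. Let $\Eu(V)\in\C[\ft]$ be the product of the weights of $V$.

\subsection{The automorphic space}
Fix a unitary character $\chi$ of $T(F)\backslash T(\A)$ and $\lambda\in\fa$. Put $\theta=\chi|\cdot|^\lambda$ and $\theta_t=\theta|\cdot|^t$, and let $W_\theta$ be the stabilizer of $\theta$ in $W$. Let $\cA^2(\theta)$ be the space of automorphic forms that are square-integrable modulo the centre, have cuspidal support on $B$, and have all their exponents in $W\theta$. These spaces span the part of the discrete spectrum supported on $B$.

\subsection{The spectral side}\label{ss:spectral}
The group $W_F$ acts on $\dg$ through a Langlands parameter $\varphi_\chi$ of $\chi$. The fixed algebra $\fg=\dg^{W_F}$ is reductive, with Cartan subalgebra $\ft$. A numerical subscript, as in $\fg_1$, denotes an eigenspace of $\lambda$. Let $H\subset\dG$ be the connected group with Lie algebra $\fh=\fg_0$. Let $D$ be its maximal torus with Lie algebra $\ft$, and $W_H\subset W_\theta$ its Weyl group. For $y\in\fa$ let $P_y\subset H$ be the parabolic subgroup with Lie algebra $\fh^{y\ge0}$. Using completed $L$-functions, put
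\[
\Lambda_x(t)=\prod_{\gamma(x)>0}\Lambda\bigl(1+\gamma(\lambda+t),\dg[\gamma]\bigr).
\]

\begin{defn}
We call $\theta$ \emph{distinguished} if $\fg$ is semisimple and $2\lambda$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\fg$ whose nilpotent element $e\in\fg_1$ is distinguished.
\end{defn}

Equivalently, $\theta$ comes from a discrete Arthur parameter $W_F\times SL_2(\C)\to{}^LG$ extending $\varphi_\chi$. For such $\theta$, the orbit $He$ is open in $\fg_1$, and we record the central zeros in the space
\begin{equation}\label{eq:U}
\bU=\bigoplus_\sigma\Hom_{W_F}(\sigma,\dg_{-1/2})^{\oplus m_\sigma},\qquad m_\sigma=\operatorname{ord}_{s=1/2}\Lambda(s,\sigma).
\end{equation}
Here $\sigma$ runs over the irreducible constituents of $\dg$; see \S\ref{ss:zeros} for groups that are not absolutely almost simple. The element $e$ defines a nondegenerate quadratic form $q$ on $\bU$ (\S\ref{ss:zeros}). Let $\bU_-$ be an oriented real form of $\bU$ on which $q$ is negative definite. For a chamber $x$, the variety
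\[
\cB_x=\{gP_x\in H/P_x\mid g^{-1}e\in\fg_1^{x>0}\}
\]
is smooth and projective. It carries the isotropic subbundle $\cU_x$ of the trivial bundle $\bU$ with fibres $g\bU^{x>0}$. Let $\mathsf e_x\in\rH^*(\cB_x,\C)$ be the Euler class of the oriented real bundle $\bU/(\cU_x\oplus\bU_-)$.

We also need two characters. The maximal torus of the simply connected cover of $G_{\mathrm{der}}$ is induced, so each $u\in W_\theta$ has a representative in $\dG$ that centralizes $\varphi_\chi$. Multiplying it by an element of $H$ gives an element $s_u$ that also fixes $e$. The sign $\det(s_u|\bU)$ is Arthur's sign character \cite{A}. Next, if the data are unramified, the global intertwining operator of $u$ at $\theta_t$ multiplies the spherical vector by a scalar $c(u,t)$. We put
\[
\epsilon_K(u)=\lim_{t\to0}c(u,t)\,\Lambda_{x_0}(t)/\Lambda_{x_0}(ut).
\]
This is a character of $W_\theta/W_H$ (\S\ref{ss:rewrite}).

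\subsection{Statements}
The first result has no hypothesis at the finite places.

\begin{thmintro}\label{thm:1}
If $\cA^2(\theta)$ contains a nonzero vector fixed by $K_\infty$, then $\theta$ is distinguished.
\end{thmintro}

For a function field this covers the whole residual spectrum supported on $B$. The second result gives the exact answer in the spherical case.

\begin{thmintro}\label{thm:2}
Suppose that $K_v$ is hyperspecial for all finite $v$, that $\chi$ is trivial on $T(\A)\cap K$, and that $\theta$ is distinguished. Then $\dim\cA^2(\theta)^K\le1$, with equality if and only if
\begin{enumerate}
\item[(a)] for some chamber $x$, the class $\mathsf e_x\cap[\cB_x]$ has nonzero image in $\rH_*(H/P_x,\C)$, and
\item[(b)] $\epsilon_K(u)=\det(s_u|\bU)$ for all $u\in W_\theta$.
\end{enumerate}
\end{thmintro}

When (a) holds, the determinant in (b) does not depend on the choice of $s_u$. If $\bU=0$, then (a) holds for $x$ near $\lambda$.

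Now let $F$ be a number field, with $K$ and $\chi$ as in Theorem \ref{thm:2}. Let $L^2_\chi$ be the space of $K$-fixed $L^2$-functions with cuspidal support in the class of $(T,\chi)$. Let $L^2_{\chi,0}$ be the closed span of the normalized pseudo-Eisenstein series of \cite{DMHO1}, recalled in Section \ref{s:norm}. Langlands decomposes $L^2_\chi$ into pieces induced from spherical discrete forms on Levi subgroups. Theorems \ref{thm:1} and \ref{thm:2} list these forms, and each has its own space $\bU$.

\begin{corintro}\label{cor}
The space $L^2_{\chi,0}$ is the sum of the pieces with $\bU=0$. The equality $L^2_{\chi,0}=L^2_\chi$ holds in the following cases:
\begin{enumerate}
\item[(i)] $\chi$ is fixed by the stabilizer in $W$ of its family of twists, and no $\Lambda(s,\dg[\gamma])$ vanishes at $s=1/2$;
\item[(ii)] $G$ is split with classical simple factors, and $\chi$ is arbitrary.
\end{enumerate}
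It fails for certain unramified data on $U(5)$ and on split $E_8$.
\end{corintro}

The first condition in (i) can always be achieved by a twist \cite{DMHO1}.

De Martino, Heiermann and Opdam \cite{DMHO1,DMHO2} studied $L^2_{\chi,0}$ for unramified data. They proved the equality $L^2_{\chi,0}=L^2_\chi$ for $G$ split and $\chi=1$, with computer assistance for the exceptional groups, extending work of M\oe glin \cite{M1}. Kazhdan and Okounkov \cite{KO1} treated the same split spherical case geometrically, over all global fields. In that case Hegde \cite{He} gave a short proof that the expected forms are square-integrable. A sequel on general unramified data for split groups is announced in \cite{KO2}, and may overlap with Theorem \ref{thm:2} for such groups.

For classical groups, Theorem \ref{thm:1} and conditions at $s=1/2$ belong to the endoscopic theory \cite{A2,M2}. For exceptional groups there are results in low rank and for degenerate Eisenstein series; see for example \cite{Ki,HS}. Over function fields, \cite{GLR} formulates conjectures on the unramified discrete spectrum of split groups, and \cite{OA} treats their cusp forms at all levels.

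Our proof uses no contour shifts. It identifies $\cA^2(\theta^{-1})$ with a space of linear forms on a quotient of an explicit module, and studies that module through the vanishing cycles of a polynomial built from the functional equation. The use of Springer fibres, and of a quadratic space attached to the zeros, comes from \cite{KO1,KO2}. The formalism is modelled on cohomological Hall algebras with potential \cite{KS}. Lemma \ref{lem:acyclic} is a relative of the induction theorem of \cite{KL}, and Lemma \ref{lem:factor} of cosection localization \cite{KiL}. The class $\mathsf e_x$ is a square root Euler class in the sense of \cite{EG3}.

One expects Theorem \ref{thm:1} to hold without the condition at infinity. We do not prove this: the model of Section \ref{s:pot} describes the poles of non-Archimedean intertwining operators only. Nor do we compute multiplicities of ramified representations.

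\section{Eisenstein series near a point}

Let $\cO$ be the ring of holomorphic germs at $0\in\ft$. For now $\theta$ is arbitrary.

\subsection{Real zeros}\label{ss:zeros}
The adjoint group of $G$ is a product of restrictions of scalars of absolutely simple groups. By Shapiro's lemma, $\fg$ and the functions $\Lambda(s,\dg[\gamma])$ can be computed factor by factor, each over its field of definition. All sums over $\sigma$ are formed in this way.

For an absolutely simple factor, $\dg$ is a sum of representations induced from characters of subgroups of index at most $3$. Their irreducible constituents $\sigma$ are again monomial, so each $\Lambda(s,\sigma)$ is a Hecke $L$-function. Its real zeros lie in $(0,1)$. It has no real pole unless $\sigma=1$, and then it has simple poles at $0$ and $1$. Let $m(\sigma,s)$ be its order at $s\in(0,1)$. The functional equation gives $m(\sigma,s)=m(\sigma^\vee,1-s)$. If $\sigma$ is orthogonal, its root number is $1$ \cite{FQ,De}, so $m(\sigma,1/2)$ is even.

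For $-1<b<0$ put
\[
\bE^b=\bigoplus_\sigma\Hom_{W_F}(\sigma,\dg)\otimes\C^{m(\sigma,1+b)}.
\]
The Killing form makes the summand indexed by $(\sigma,b)$ dual to the one indexed by $(\sigma^\vee,-1-b)$. Suppose that these indices coincide. Then either $\Hom_{W_F}(\sigma,\dg)$ is symplectic, or it is orthogonal and $m(\sigma,1/2)$ is even. Hence $\bigoplus_b\bE^b$ has a symplectic form $\omega$ that pairs $\bE^b$ with $\bE^{-1-b}$ and is invariant under the centralizer of $\varphi_\chi$. Put
\[
\bU=\bigoplus_b(\bE^b)_b,\qquad \bV=\fg_1\oplus\bU .
\]
For $e\in\fg_1$, the quadratic form $u\mapsto\omega(eu,u)$ on $\bU$ has radical $\{u\mid eu=0\}$. If $\theta$ is distinguished, only $b=-1/2$ contributes, and we recover \eqref{eq:U} and its nondegenerate form $q$.

Comparing zeros and poles at $t=0$, we find that, up to a unit of $\cO$,
\begin{equation}\label{eq:divisor}
\Lambda_x^{-1}=\frac{\Eu(\fh^{x>0})\Eu(\fg_{-1}^{x>0})}{\Eu(\bU^{x>0})}=\pm J\Delta_x,
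\end{equation}
where
\[
J=\frac{\Eu(\fh/\ft)}{\Eu(\bU)},\qquad \Delta_x=\frac{\Eu(\bV^{x<0})}{\Eu(\fh^{x<0})}.
\]
The function $J$ is $W_\theta$-invariant.

\subsection{Square-integrable forms as linear forms}
Let $S$ be a finite set of finite places. Assume that for $v\notin S$ the character $\chi_v$ is trivial on $T(F_v)\cap K_v$, and that $K_v$ is hyperspecial if $v$ is finite. Put $K^S=\prod_{v\notin S}K_v$.

For $x=w^{-1}x_0$, let $\cF_x$ be the $\cO$-module of germs of holomorphic $K$-finite, $K^S$-fixed sections of $\Ind_B^G(w\theta_t)$. The standard intertwining operator $M_{z|x}$ takes $\cF_x$ to meromorphic sections for $z$. For $u\in W_\theta$, the substitution $(u\phi)(t)=\phi(u^{-1}t)$ maps $\cF_x$ onto $\cF_{ux}$. Define
\[
\Sigma\phi=\sum_{u\in W_\theta}M_{x_0|ux}(u\phi),\qquad\phi\in\cF_x.
\]
Call a chamber \emph{bad} if its closure contains some $y\ne0$ with $\langle\lambda,y\rangle\le0$. Put
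\[
\cI=\sum_x\Sigma\cF_x,\qquad\cI^-=\sum_{x\ \mathrm{bad}}\Sigma\cF_x.
\]
These are modules over $\cO^{W_\theta}$, whose maximal ideal we denote by $\mathfrak m$.

\begin{lem}\label{lem:dual}
The space $\cA^2(\theta^{-1})^{K^S}$ embeds in the dual of $\cI/\cI^-$. If $S=\emptyset$, every linear form on $\cI/(\cI^-+\mathfrak m\cI)$ is in the image.
\end{lem}

\begin{proof}
The discrete spectrum is spanned by iterated residues of cuspidal Eisenstein series \cite[V.3.13]{MW}. By the functional equations, a form in our space is therefore a sum of forms
\[
\varphi=\partial\bigl(\delta(t)E(\xi,\theta_t^{-1})\bigr)\big|_{t=0}.
\]
Here $\xi$ is a flat section, $\delta$ is a product of linear forms that clears the poles, and $\partial$ is a differential operator with constant coefficients.

Pair the constant term of $\varphi$ with $\phi\in\cF_x$. By the constant term formula and the adjunction of intertwining operators \cite[II.1]{MW}, the result is $\partial(\delta\cdot(\xi,\Sigma\phi))(0)$. So any sum $\varphi$ of such forms defines a linear form $\ell_\varphi$ on $\cI$. It vanishes on $\Sigma\cF_{w^{-1}x_0}$ exactly when $(w\theta)^{-1}$ is not an exponent of $\varphi$.

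A form supported on $B$ is determined by its constant term. It is square-integrable if and only if the real parts of its exponents lie in the open negative obtuse cone \cite[I.3.7, I.4.11]{MW}. This says that $\ell_\varphi(\cI^-)=0$.

If $S=\emptyset$, we may choose $\delta$ with $\delta\cI\subset\cO$. By the Artin--Rees lemma, every linear form on $\cI/\mathfrak m\cI$ has the shape $\partial(\delta\,\cdot\,)(0)$, and so equals some $\ell_\varphi$.
\end{proof}

\subsection{Local normalizations}
Restricting $\varphi_\chi$ to $W_{F_v}$ gives local objects $\ft_v\supset\ft$, $\fg_v\supset\fg$, $H_v\supset H$, $D_v$, $\cO_v$ and $L_{v,x}$, the last being the analogue of $\Lambda_x$. Let $W_v\supset W_H$ be the Weyl group of $H_v$, and put $\bN_v=(\fg_v)_{-1}$. Every chamber of $\fa$ lies in a unique local chamber.

Fix a generic automorphic character of the unipotent radical of $B$. The Jacquet integral attaches to a local section $\phi$ a Whittaker function $\cW_v(\phi)$, holomorphic in $t\in\ft_v$. For adjacent local chambers $x,z$, let $N$ be the multiple of the local intertwining operator $M_v$ for which
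\[
L_{v,z}\cW_v(N\phi)=L_{v,x}\cW_v(\phi).
\]
Let $L(s)$ be the product of the factors $L_v(s+\gamma(\lambda+t),\dg[\gamma])$ over the local roots with $\gamma(x)>0>\gamma(z)$. The rank one local coefficient is the Artin $\gamma$-factor, up to a unit \cite{Sh1,Sh2,KeS}, \cite[\S1.3]{Lo}. Hence $N$ is a unit times $L(1)L(0)^{-1}M_v$. We need three standard facts in rank one.
\begin{enumerate}
\item[(N1)] For finite $v$, the operator $L(1)^{-1}N$ is holomorphic. Indeed, the poles of $M_v$ lie on the unitary axis, where $N$ is holomorphic.
\item[(N2)] For $v\notin S$, the operator $N$ multiplies the spherical vector by a unit. This is the Gindikin--Karpelevich formula; see \cite{H}.
\item[(N3)] If the wall is the kernel of a root of $\fh_v$, then $N$ is holomorphic and equals the identity along the wall. Indeed, $L(0)$ has a pole there, so the Plancherel density vanishes and the rank one unitary principal series is irreducible. Thus $N$ is a scalar, and it is $1$ because $N$ preserves the Whittaker functional.
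\end{enumerate}

For $v\in S$, let $\cL_{v,x}$ be the free $\cO_v$-module of all $L_{v,x}\cW_v(\phi)$, where $\phi$ runs over the holomorphic germs of sections for $x$. The group $W_v$ acts through the variable $t$, and $w\cL_{v,x}=\cL_{v,wx}$. At $t=0$ the function $L(1)^{-1}$ is a unit times $\Eu(\bN_v^{x>0,z<0})$. Applying (N1) along a minimal gallery gives, for all local chambers,
\begin{equation}\label{eq:lattice}
\Eu(\bN_v^{x>0,z<0})\,\cL_{v,x}\subset\cL_{v,z}.
\end{equation}
Let $\alpha$ be a root of $\fh_v$. No weight of $\bN_v$ is proportional to $\alpha$, because $\alpha(\lambda)=0$. So the modules $\cL_{v,x}$ all have the same localization $\cL_{v,\alpha}$ at the prime $(\alpha)$. By (N3),
\begin{equation}\label{eq:reflection}
(1-s_\alpha)\cL_{v,\alpha}\subset\alpha\cL_{v,\alpha}.
\end{equation}

For $v\notin S$, apply $L_{v,x}\cW_v$ to the spherical vector. By (N2), the resulting function spans an $\cO_v$-line that is independent of $x$. By (N3), the reflections of $W_v$ act trivially on the fibre of this line at $0$, so it has a $W_v$-invariant generator. For almost all $v$ the function itself is independent of $x$ and equals $1$ at the identity \cite{CS}. Let $\cW^0$ be the product of the invariant generators over $v\notin S$, restricted to $\ft$.

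\subsection{Rewriting the quotient}\label{ss:rewrite}
Let $\cL_x$ be the tensor product over $\cO$ of the restrictions to $\ft$ of the $\cL_{v,x}$, for $v\in S$. With $\Sym=\sum_{u\in W_H}u$, put
\[
I=\sum_x\Sym(\Delta_x\cL_x),\qquad I^-=\sum_{x\ \mathrm{bad}}\Sym(\Delta_x\cL_x).
\]

\begin{prop}\label{prop:rewrite}
If $I=I^-$, then $\cA^2(\theta^{-1})^{K^S}=0$. If $S=\emptyset$, then $\cI/\cI^-$ is isomorphic to the subspace of $I/I^-$ on which $W_\theta$ acts by $\epsilon_K^{-1}$.
\end{prop}

\begin{proof}
Let $\cW(\phi)=\prod_v\cW_v(\phi_v)$ be the Whittaker coefficient of the Eisenstein series of $\phi$. The map $\cW$ is injective on meromorphic sections, because the induced representations are irreducible for very general $t$. The functional equation of Eisenstein series gives $\cW M_{z|x}=\cW$, hence $\cW\Sigma\phi=\sum_{u\in W_\theta}u\cW(\phi)$.

By \eqref{eq:divisor} we have $\cW(\cF_x)=J\cW^0\Delta_x\cL_x$. Thus $\cW(\cI)$ is the image of $J\cW^0I$ under summation over $W_\theta/W_H$, and similarly for $\cI^-$ and $I^-$. The first claim now follows from Lemma \ref{lem:dual}.

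Let $S=\emptyset$ and let $\phi^0$ be the spherical section for $x_0$. The line $\cO\cW^0$ is generated by $\Lambda_{x_0}\cW(\phi^0)$ and is stable under $W_\theta$. Since $\cW(\phi^0)(t)=c(u,t)\cW(\phi^0)(ut)$, the group $W_\theta$ acts on its fibre at $0$ by $\epsilon_K$. Choosing a generator that transforms by $\epsilon_K$ gives the second claim.
\end{proof}

\section{A potential on the dual side}\label{s:pot}

Fix a chamber $x_1$. For $v\in S$, let $X_v$ be the vector bundle over the flag variety of $H_v$ whose fibre at the Borel subgroup of $x_1$ is $\bN_v^{x_1>0}$. It maps properly to $\bN_v$. We obtain a smooth $H$-variety and a proper map
\[
p:X=\bV\times\prod_{v\in S}X_v\longrightarrow\bV'=\fg_1\oplus\bU\oplus\bigoplus_{v\in S}\bN_v.
\]
The representation $\bV'$ has no zero weight. Consider the invariant function
\[
f(e,u,(n_v))=\omega(eu,u)+\sum_{v\in S}\langle e,n_v\rangle
\]
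on $\bV'$ and on $X$, and the closed set $C=\{\re f\ge0\}\subset X$. For a subset of $X$, a subscript $e$ denotes its fibre over $e\in\fg_1$.

For $y\in\fa$ put $X[y]=p^{-1}(\bV'^{\,y\ge0})$, and define closed subvarieties
\[
\cN=\bigcup_xH\cdot X[x],\qquad\cN^-=\bigcup_{x\ \mathrm{bad}}H\cdot X[x].
\]
By the Hilbert--Mumford criterion, $\cN$ is the preimage of the null cone of $\bV'$. In particular $f$ vanishes on $\cN$. We claim that
\begin{equation}\label{eq:bruhat}
\cN\cap X[y]\subset\cN^-\qquad\text{if }y\neq0\text{ and }\langle\lambda,y\rangle\le0.
\end{equation}
Indeed, since $H=P_yW_HP_x$, a point on the left is $P_y$-conjugate to a point of $X[y]\cap X[z]$ for some chamber $z$. This set lies in $X[y+\varepsilon z]$, and the chamber of $y+\varepsilon z$ is bad for small $\varepsilon>0$.

We write $A^H$ and $\BM^H$ for equivariant Chow groups and Borel--Moore homology with complex coefficients \cite{EG1}. We identify $\BM^H(C)$ with the equivariant cohomology of $X$ with supports in $C$. Let $\cE\supset\cE^-$ be the images of $A^H(\cN)$ and $A^H(\cN^-)$ in $\BM^H(C)$.

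\begin{prop}\label{prop:main}
If $\theta$ is not distinguished, then $\cE=\cE^-$. If $\theta$ is distinguished and $e$ lies in the open orbit, then $\cE^-$ contains the kernel of the restriction map $\cE\to\BM(C_e)$.
\end{prop}

The proof treats one $H$-orbit in $\fg_1$ at a time. There are finitely many of them \cite{KL}.

\subsection{The fibre over a nilpotent element}
Let $e\in\fg_1$. After conjugation, its stabilizer $H_e$ has a maximal torus $D_e\subset D$.

\begin{lem}\label{lem:y}
If $D_e=1$, then $\theta$ is distinguished, $He$ is open and $H_e$ is finite. Otherwise $D_e$ has no fixed vector in $\fg_1/[\fh,e]$, and it has a cocharacter $y\neq0$ such that
\begin{enumerate}
\item[(i)] $y$ and $D_e$ have the same fixed points in $X$;
\item[(ii)] the kernel of $e$ on $\bU$ and on each $\bN_v$ has positive $y$-weights;
\item[(iii)] $\langle\lambda,y\rangle\le0$, with strict inequality if $He$ is not open.
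\end{enumerate}
\end{lem}

\begin{proof}
There is an $\mathfrak{sl}_2$-triple $(e,h,e')$ with $h\in\fh$ and $e'\in\fg_{-1}$, and its centralizer in $H$ is a Levi factor of $H_e$ \cite[\S2]{KL}. We may assume that this centralizer contains $D_e$. Then $\nu=\lambda-h/2$ lies in the real Lie algebra of $D_e$, and $h$ is orthogonal to that Lie algebra.

Vectors killed by $e$ have $h$-weights $\ge0$, and $\lambda$ has negative eigenvalues on $\bU$ and $\bN_v$. So $\nu$ has negative eigenvalues on the kernels in (ii). The $h$-weights of $\fg_1/[\fh,e]$ are $\le0$, so $\nu$ has positive eigenvalues there.

If $\nu\ne0$, choose a generic $y$ in a direction close to $-\nu$, and note that $\langle\lambda,-\nu\rangle=-\langle\nu,\nu\rangle<0$. If $\nu=0$, the kernels and the quotient vanish, $He$ is open, and $H_e$ centralizes the triple. Then any generic $y$ works, unless $D_e=1$. In that case the triple has zero centralizer in $\fg$, so $\theta$ is distinguished.
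\end{proof}

In the next two lemmas $D_e\ne1$, and $y$ is as in Lemma \ref{lem:y}.

\begin{lem}\label{lem:acyclic}
The map $\BM^{D_e}(C_e\cap X[y])\to\BM^{D_e}(C_e)$ is an isomorphism.
\end{lem}

\begin{proof}
It suffices to show that $C_e\setminus X[y]$ has no compactly supported cohomology. Order the summands $\bU,\bN_v$. For a point of $X_e\setminus X[y]$, take the first summand in which its image has a component of negative $y$-weight. Let $m\ne0$ be the component of lowest weight $-k<0$ in that summand. The summand and $k$ define a finite stratification, and on each stratum we consider the map to $m$. By Lemma \ref{lem:y}(ii), $em\neq0$.

If $m\in\bU$, choose $z\in\bU$ of weight $k$ with $\omega(em,z)\neq0$, and let $s\in\C$ act by translation by $sz$. If $m\in\bN_v$, choose $z\in\fh_v$ of weight $k$ with $\langle e,[z,m]\rangle\neq0$, and let $s$ act on $X_v$ by $\exp(sz)$. In both cases the action preserves the fibre over $m$. As $e$ has weight $0$, it changes $f$ by a fixed nonzero multiple of $s$.

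So the fibre is a product $\C\times Y$ on which $f$ is the first coordinate. Its intersection with $C$ is the product of $Y$ and a closed half-plane, which has no compactly supported cohomology. The Leray spectral sequence with compact supports finishes the proof.
\end{proof}

\begin{lem}\label{lem:sat}
Let $R=\rH^*_{D_e}(\mathrm{pt})$ and $b\in M=\BM^{D_e}(C_e)$. Suppose that $gb$ comes from $A^{D_e}(\cN_e)$ for some nonzero $g\in R$. Then $b$ comes from $A^{D_e}(\cN_e\cap X[y])$.
\end{lem}

\begin{proof}
The variety $X_e$ is an equivariant vector bundle over a smooth projective variety, and $X_e\cap X[y]$ is the set of its points that have a limit under $y$. By the Bia\l ynicki-Birula decomposition, this set has a closed filtration whose strata $Y_i^+$ are affine bundles over the components $Y_i$ of the fixed locus. Invariant functions take the same value at a point and at its limit. Hence $C\cap Y_i^+$ and $\cN\cap Y_i^+$ are the preimages of $C\cap Y_i$ and $\cN\cap Y_i$.

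The homology of the stratum $C\cap Y_i^+$ is the free module $R\otimes\BM(C\cap Y_i)$. By the localization theorem, the connecting maps in the long exact sequences of the filtration have torsion image. By induction their targets are free, so they vanish. Together with Lemma \ref{lem:acyclic}, this shows that $M$ is filtered with graded pieces $R\otimes\BM(C\cap Y_i)$.

Choose algebraic cycles on each $\cN\cap Y_i$ that give a basis of the image of $A(\cN\cap Y_i)$ in $\BM(C\cap Y_i)$. Pull them back to $Y_i^+$ and take closures. The resulting classes come from $A^{D_e}(\cN_e\cap X[y])$, and they form a basis of a direct summand $M'$ of the free module $M$. By localization for Chow groups \cite{EG2}, the image of $A^{D_e}(\cN_e)$ has the same rank as $M'$. It contains $M'$, so it equals $M'$. Since $M/M'$ is torsion-free, $b\in M'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
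Number the orbits in $\fg_1$ so that each union $O_1\cup\dots\cup O_j$ is open. Let $a\in\cE$, and in the distinguished case assume that $a$ lies in the stated kernel. Suppose that $a$ restricts to zero over $O_1\cup\dots\cup O_{j-1}$. We subtract an element of $\cE^-$ so that it restricts to zero over $O_1\cup\dots\cup O_j$.

Let $e\in O_j$. If $D_e=1$, then $j=1$ and the homology over $O_1$ is $\BM(C_e)^{H_e}$, so there is nothing to do. Assume $D_e\neq1$. Over $O_1\cup\dots\cup O_j$, the class $a$ is the push-forward of a class
\[
b\in\BM^H(C|_{O_j})=\BM^{H_e}(C_e).
\]
Restrict to the fibre $X_e$ and to the torus $D_e$. The self-intersection formula gives
\[
a|_{X_e}=\Eu(\fg_1/[\fh,e])\,b,
\]
and this Euler class is nonzero by Lemma \ref{lem:y}. The left side comes from $A^{D_e}(\cN_e)$, by the refined Gysin map. By Lemma \ref{lem:sat} and \eqref{eq:bruhat}, the restriction of $b$ to $D_e$ comes from $A^{D_e}(\cN^-_e)$.

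Restriction from $H_e$ to $D_e$ has a left inverse that commutes with proper push-forward and with the cycle map. Up to a nonzero constant, it is multiplication by the Euler class of the flag variety of $H_e$, followed by integration over that variety. Hence $b$ comes from $A^{H_e}(\cN_e^-)=A^H(\cN^-|_{O_j})$. Taking closures of cycles gives the required element of $\cE^-$. \qed

\section{Proof of Theorem \ref{thm:1}: from cycles to Whittaker functions}

The Chevalley involution shows that $\theta$ is distinguished if and only if $\theta^{-1}$ is. Every $K_\infty$-fixed automorphic form is fixed by $K^S$ for large $S$. So by Proposition \ref{prop:rewrite}, it suffices to prove that $I=I^-$ when $\theta$ is not distinguished.

Fix a chamber $x_1$ and elements $\phi_v\in\cL_{v,x_1}$ for $v\in S$. Form $X$ with this chamber. The $D_v$-fixed points of $X_v$ are indexed by $W_v$. For $c\in\rH^*_{D_v}(X_v)$ put
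\[
\Phi_v(c)=\sum_{w\in W_v}\frac{c|_w}{\Eu(\fh_v^{wx_1<0})}\;w\phi_v.
\]
For a chamber $z$, let $X_v[z]$ be the preimage of $\bN_v^{z>0}$ in $X_v$.

\begin{lem}\label{lem:Phi}
If $c$ is supported on $X_v[z]$, then $\Phi_v(c)\in\cL_{v,z}$.
\end{lem}

\begin{proof}
The restriction of $c$ to the fibre $\bN_v^{wx_1>0}$ of the bundle $X_v$ is supported on the subspace where $z>0$. So $c|_w$ is divisible by $\Eu(\bN_v^{wx_1>0,z<0})$, and \eqref{eq:lattice} gives $c|_w\cdot w\phi_v\in\cL_{v,z}$.

Since $\cL_{v,z}$ is free, it remains to exclude a simple pole along each root $\alpha$ of $\fh_v$. Pair the terms $w$ and $s_\alpha w$. Their denominators are opposite. The values $c|_w$ and $c|_{s_\alpha w}$ agree modulo $\alpha$, because the two points lie on a projective line fixed by $(\ker\alpha)^\circ$. The elements $w\phi_v$ and $s_\alpha w\phi_v$ agree modulo $\alpha$ by \eqref{eq:reflection}. So the residues cancel.
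\end{proof}

The $D$-fixed points of $X$ are indexed by $\prod_vW_v$. The product of the formulas for the $\Phi_v$, restricted to $\ft$, defines a map $\Phi$ on $\rH^*_D(X)$. It is $\C[\ft]$-linear and $W_H$-equivariant.

We have $X[z]=\bV^{z>0}\times\prod_vX_v[z]$. Each $X_v[z]$ is a vector bundle over each Schubert cell for $z$, so it has a $D_v$-stable affine paving. Hence $A^D(X[z])$ is generated over $\C[\ft]$ by products of closures of cells. Lemma \ref{lem:Phi} gives
\begin{equation}\label{eq:Phi}
\Phi\bigl(A^D(X[z])\bigr)\subset\Eu(\bV^{z<0})\,\cL_z.
\end{equation}
Push-forward along the proper map $H\times_{P_z}X[z]\to X$ defines a map
\[
\ind_z:A^D(X[z])=A^H(H\times_{P_z}X[z])\longrightarrow\cE.
\]
Proper surjections induce surjections on Chow groups with complex coefficients. So the images of the $\ind_z$ span $\cE$, and those with $z$ bad span $\cE^-$. By the localization formula on $H/P_z$, the image of $\ind_z(c)$ in $\rH^*_D(X)$ is
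\begin{equation}\label{eq:ind}
\Sym\bigl(c/\Eu(\fh^{z<0})\bigr).
\end{equation}

Let $c$ be the class of the product of $\bV^{x_1>0}$ and the fibres of the $X_v$ over their base points. Then $\Phi(c)=\Eu(\bV^{x_1<0})\prod_v\phi_v$. For $g\in\C[\ft]$, Proposition \ref{prop:main} writes $\ind_{x_1}(gc)$ as a sum of classes $\ind_z(c_z)$ with $z$ bad. Apply $\Phi$, and use \eqref{eq:ind} and \eqref{eq:Phi}. We get
\[
\Sym\Bigl(g\,\Delta_{x_1}\prod_v\phi_v\Bigr)\in I^-.
\]
As $x_1$, $g$ and the $\phi_v$ vary, these elements generate $I$ over $\cO^{W_H}$. Therefore $I=I^-$. \qed

\section{Proof of Theorem \ref{thm:2}: the open orbit}

Now $S=\emptyset$, $X=\bV$, and $\theta$ is distinguished. Since $-\lambda$ is conjugate to $\lambda$ under the Weyl group of $\fg$, we have $\bar\theta\in W\theta^{-1}$. Complex conjugation thus identifies $\cA^2(\theta)$ with $\cA^2(\theta^{-1})$.

Let $O=He$ be the open orbit. We choose $\bU_-$ stable under the finite group generated by $H_e$ and the $s_u$; all choices of $\bU_-$ are isotopic. The pair $(\bU,\bU\setminus C_e)$ retracts onto $(\bU_-,\bU_-\setminus0)$. So $\BM(C_e)$ is a line, spanned by the class of $\bU_+=i\bU_-$. For $a\in\cE$ define $\kappa(a)\in\C$ by
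\[
a|_{X_e}=\kappa(a)[\bU_+].
\]
Up to a fixed sign, this is the intersection number with $\bU_-$.

Put $Y_x=H\times_{P_x}\bV^{x>0}$. Its fibre over $e$ is the total space of $\cU_x$, and $e$ is a regular value because $O$ is open. So for $g\in\C[\ft]=A^H(Y_x)$,
\begin{equation}\label{eq:kappa}
\kappa(\ind_xg)=\pm\int_{\cB_x}g\cdot\mathsf e_x.
\end{equation}
Since $\C[\ft]$ maps onto $\rH^*(H/P_x)$, condition (a) says exactly that $\kappa\neq0$.

We use stability with respect to $\lambda$. A point of $\bV$ is stable (semistable) if $\langle\lambda,y\rangle>0$ (respectively $\ge0$) for every nontrivial cocharacter $y$ of $H$ under which it has a limit.

\begin{lem}\label{lem:stable}
The points of $O\times\bU$ are stable. The semistable critical points of $f$ are the points of $O\times0$. Moreover $\cE^-=\ker\kappa$.
\end{lem}

\begin{proof}
Suppose that $e$ has a limit under $y\ne0$. Then $e$ and $\lambda$ lie in the proper parabolic subalgebra $\fg^{y\ge0}$. This is the stabilizer of a highest weight line in a representation of $\fg$, and $\lambda$ acts on the line by a positive multiple of $\langle\lambda,y\rangle$. As $e$ kills the line, $\langle\lambda,y\rangle\ge0$. Equality would put the whole triple in the parabolic subalgebra, hence in a proper Levi subalgebra, which is impossible. (This argument is also used in \cite{He}.)

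A critical point $(e_1,u)$ satisfies $e_1u=0$. If $e_1\in O$, this forces $u=0$. Otherwise the cocharacter of Lemma \ref{lem:y} for $e_1$ destabilizes the point.

By the first assertion $\cN^-$ does not meet $O\times\bU$, so $\kappa(\cE^-)=0$. The reverse inclusion is Proposition \ref{prop:main}.
\end{proof}

\begin{lem}\label{lem:factor}
The form $\kappa$ factors through the map $\cE\to\rH^*_H(\bV)$.
\end{lem}

\begin{proof}
We may assume that $\kappa(\ind_xg)\ne0$ for some $x$ and $g$. Let $\pi:Y_x\to\bV$ be the natural projective map. Linearize $Y_x$ by a generic ample bundle on $H/P_x$, twisted by a large multiple of the character $\langle\lambda,\cdot\rangle$. The Hilbert--Mumford criterion gives
\[
\pi^{-1}(\bV^{s})\subset Y_x^{s}\subset Y_x^{ss}\subset\pi^{-1}(\bV^{ss}).
\]
The stabilizer of a closed orbit in $Y_x^{ss}$ is reductive and lies in a Borel subgroup, so its identity component is a torus. Only finitely many tori occur up to conjugacy, and the linearization must be trivial on them. By genericity they are trivial, so $Y_x^s=Y_x^{ss}$. Also $\C[Y_x]^H=\C$. Hence $Q=[Y_x^s/H]$ is a compact orbifold, and
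\[
\ell(a)=\int_Qg\cdot\pi^*a
\]
is a linear form on $\rH^*_H(\bV)$. By Lemma \ref{lem:stable}, $Q$ contains $[\cU_x/H_e]$ as an open subset.

Let $a\in\cE$, viewed as a class with coefficients in $R\Gamma_C\C$. The map $\pi$ sends $Y_x^s$ into $V_0=f^{-1}(0)\cap\bV^{ss}$. The restriction of $R\Gamma_C\C$ to $V_0$ is the complex of vanishing cycles. It is supported on the critical locus, which is $O\times0$ by Lemma \ref{lem:stable}. So the image of $a$ in $\rH^*_H(V_0)$ lifts canonically to a class supported on $O\times0$, and this lift can be computed on the open set $O\times\bU$.

There $a$ is $\kappa(a)$ times the Thom class of $\bU_+$, a subspace that meets $\{q=0\}$ only at the origin. Consequently
\[
\ell(a)=\pm\frac{\kappa(a)}{|H_e|}\int_{\cB_x}g\cdot\mathrm{Euler}\bigl(\bU/(\cU_x\oplus\bU_+)\bigr).
\]
Multiplication by $i$ preserves $\cU_x$ and exchanges $\bU_+$ and $\bU_-$. By \eqref{eq:kappa} we obtain
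\[
\ell(a)=\pm|H_e|^{-1}\kappa(\ind_xg)\,\kappa(a),
\]
with a sign independent of $a$. So $\kappa$ is a multiple of $\ell$.
\end{proof}

We can now finish the proof. By \eqref{eq:ind}, the images of $\cE$ and $\cE^-$ in $\rH^*_H(\bV)=\C[\ft]^{W_H}$ are homogeneous ideals that generate $I$ and $I^-$ over $\cO^{W_H}$. By Lemmas \ref{lem:stable} and \ref{lem:factor},
\[
I/I^-\cong\cE/\ker\kappa .
\]
This is a line if (a) holds, and zero otherwise. The element $s_u$ preserves $f$, acts on $\C[\ft]^{W_H}$ as $u$, and multiplies $[\bU_+]$ by $\det(s_u|\bU)=\pm1$. So $u$ acts on $I/I^-$ by this sign. Proposition \ref{prop:rewrite} and Lemma \ref{lem:dual} now give Theorem \ref{thm:2}. \qed

\section{The normalized spectrum}\label{s:norm}

\subsection{Comparison with the full spectrum}
Regard $\Lambda_{x_0}$ as a function on the twists of the $W$-conjugates of $\chi$. Let $r$ be its product with the linear factors that cancel its poles. By the functional equation, $r$ agrees up to constants with the factor $\check r$ of \cite{DMHO1}. The normalized pseudo-Eisenstein series are those whose coefficient is $r$ times a Paley--Wiener function.

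\begin{proof}[Proof of Corollary \ref{cor}, apart from the examples]
Let $\zeta$ be the product analogous to $r$ over all roots. It is $W$-invariant and divisible by $r$, and both $\zeta$ and $\zeta/r$ are entire and bounded on vertical strips. So it defines a bounded operator on $L^2_\chi$ \cite[III.2]{MW}, with image in $L^2_{\chi,0}$.

Consider the piece induced from a spherical form $\varphi$ on a Levi subgroup $M$, with parameter $\theta$. On it, $\zeta$ acts by multiplication by $\zeta(\theta_t)$, where $t$ runs over the unitary twists for $M$. If $\bU=0$ for $(M,\theta)$, this function is nonzero almost everywhere. The piece then lies in $L^2_{\chi,0}$.

Suppose that $\bU\ne0$. In the chamber $x$ of $M$, the germ of $r$ is divisible by $\Eu(\bU^{x>0})$. The class $\ind_x(\Eu(\bU^{x>0})g)$ is carried by $\fg_1\times0$, and the class of the origin vanishes in $\BM(C_e)$. So this class lies in $\ker\kappa=\cE^-$. Hence the constant term of $\varphi$ annihilates all multiples of $r$.

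Now take the Eisenstein series induced from $\varphi$. Its constant term is a sum of images of that of $\varphi$ under intertwining operators that keep the positive roots of $M$ positive. For generic $t$ these operators are holomorphic at the exponents of $\varphi$, and they respect the factors of $r$ that belong to $M$. So the piece is orthogonal to $L^2_{\chi,0}$. This proves the first assertion.

In case (i), suppose that $\chi|\cdot|^{i\nu+\lambda}$ is distinguished for $M$. The reflections in the roots of the corresponding algebra $\fg$ fix $\chi|\cdot|^{i\nu}$. They therefore fix $\chi$, and hence $\nu$. These roots span the root space of $M$, so every root of $M$ vanishes on $\nu$. The $L$-functions that define $\bU$ thus divide the $\Lambda(s,\dg[\gamma])$, and $\bU=0$.

In case (ii), all Levi subgroups are again classical, and we may treat one simple factor of $\dg$ at a time. In type $A$, a semisimple subalgebra $\fg$ of full rank equals $\dg$, and $e$ is regular. In the other types, $\fg$ is a product of orthogonal, or of symplectic, algebras acting on an orthogonal decomposition of the standard representation. The Jordan blocks of $e$ then all have the same parity. In each case $\dg_{-1/2}=0$, so $\bU=0$.
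\end{proof}

\subsection{Examples with central zeros}
There is a quaternion extension $N/\mathbb Q$ whose two-dimensional representation $\sigma$ has root number $-1$, so that $L(1/2,\sigma)=0$ \cite{Fr}. Choose a solvable Galois extension $F/\mathbb Q$, linearly disjoint from $N$, whose completions agree with those of $N$ at infinity and at the primes ramified in $N$ \cite[Lemma 4.1.2]{CHT}. Then $NF/F$ is everywhere unramified.

Write $\sigma|_F=\Ind_E^F\eta$, with $E/F$ quadratic. The character $\eta$ of $E$ has order $4$ and is everywhere unramified. Since $\det\sigma=1$, its restriction to the id\`eles of $F$ is the quadratic character of $E/F$. Each cyclic step from $\mathbb Q$ to $F$ multiplies the $L$-function of $\sigma$ by entire Hecke $L$-functions. Hence
\[
m=\operatorname{ord}_{s=1/2}\Lambda(s,\eta)>0.
\]

In the three examples below, $e$ is regular in $\fg$. So $H=D$, and $\cB_x$ is a point if $x$ is dominant for $\fg$ and empty otherwise. Condition (a) then says that $\dim\bU^{x>0}=\frac12\dim\bU$ for one such $x$. In each example $W_\theta=1$, so (b) is automatic.

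\smallskip\noindent\emph{The group $U(3)$ of $E/F$.}
Take $\chi=(\eta,1)$ on $E^\times\times U(1)$. Then $\fg$ has roots $\pm2t$, and $\lambda=1/2$. The space $\bU$ has the single weight $-t$, with multiplicity $m$. Condition (a) fails, so there is no spherical residual form. This is the classical dependence on the central value \cite{GR}. It shows that the list in \cite[Corollary 1]{DMHO1} has to be restricted to the orbits with $\bU=0$.

\smallskip\noindent\emph{The group $U(5)$ of $E/F$.}
Take $\chi=(1,\eta,1)$ on $E^\times\times E^\times\times U(1)$. Then $\fg$ has roots $\pm t_1$ and $\pm2t_2$, and $\lambda=(1,1/2)$. The weights of $\bU$ are $-t_2$ and $t_2-t_1$, each with multiplicity $m$. The chamber $t_2>t_1>0$ satisfies (a). So a spherical residual form exists, and it is orthogonal to $L^2_{\chi,0}$.

\smallskip\noindent\emph{The split group $E_8$ over $E$.}
Let $\varphi_\chi$ be given by $\eta$ and an element of order $4$ of the dual torus with centralizer of type $D_5\times A_3$. Then
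\[
\dg=\fg\oplus(\mathbf{16}\otimes\mathbf 4)\eta\oplus(\mathbf{10}\otimes\mathbf 6)\eta^2\oplus(\overline{\mathbf{16}}\otimes\overline{\mathbf 4})\eta^3 .
\]
The eigenvalues of $\lambda$ on $\mathbf{10}\otimes\mathbf6$ are integers. On $\mathbf4$ they are $\pm\frac12,\pm\frac32$. On $\mathbf{16}$ they are the numbers $\frac12(\pm4\pm3\pm2\pm1)$, among which each integer from $-2$ to $2$ occurs twice.

So each of the eight weights of $\mathbf4\oplus\overline{\mathbf4}$ occurs as the $A_3$-component of exactly $2m$ weights of $\bU$, and $\dim\bU=16m$. Choose a generic $x$, dominant for $\fg$, whose $A_3$-component is much larger than its $D_5$-component. Exactly four of those eight weights are positive on $x$, so $\dim\bU^{x>0}=8m$. Thus (a) holds while $\bU\neq0$, and $L^2_{\chi,0}\ne L^2_\chi$. This completes the proof of Corollary \ref{cor}.

\begin{thebibliography}{DMHO2}

\bibitem[A1]{A} Arthur, J., {\it Unipotent automorphic representations: conjectures}, Ast\'erisque {\bf 171--172} (1989), 13--71.

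\bibitem[A2]{A2} Arthur, J., {\it The endoscopic classification of representations}, AMS Colloquium Publications {\bf 61}, 2013.

\bibitem[CS]{CS} Casselman, W., Shalika, J., {\it The unramified principal series of $p$-adic groups II}, Compositio Math. {\bf 41} (1980), 207--231.

\bibitem[CHT]{CHT} Clozel, L., Harris, M., Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES {\bf 108} (2008), 1--181.

\bibitem[De]{De} Deligne, P., {\it Les constantes locales de l'\'equation fonctionnelle de la fonction $L$ d'Artin d'une repr\'esentation orthogonale}, Invent. Math. {\bf 35} (1976), 299--316.

\bibitem[DMHO1]{DMHO1} De Martino, M., Heiermann, V., Opdam, E., {\it On the unramified spherical automorphic spectrum}, arXiv:1512.08566.

\bibitem[DMHO2]{DMHO2} De Martino, M., Heiermann, V., Opdam, E., {\it Residue distributions, iterated residues, and the spherical automorphic spectrum}, arXiv:2207.06773.

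\bibitem[EG1]{EG1} Edidin, D., Graham, W., {\it Equivariant intersection theory}, Invent. Math. {\bf 131} (1998), 595--634.

\bibitem[EG2]{EG2} Edidin, D., Graham, W., {\it Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. {\bf 120} (1998), 619--636.

\bibitem[EG3]{EG3} Edidin, D., Graham, W., {\it Characteristic classes and quadric bundles}, Duke Math. J. {\bf 78} (1995), 277--299.

\bibitem[Fr]{Fr} Fr\"ohlich, A., {\it Artin root numbers and normal integral bases for quaternion fields}, Invent. Math. {\bf 17} (1972), 143--166.

\bibitem[FQ]{FQ} Fr\"ohlich, A., Queyrut, J., {\it On the functional equation of the Artin $L$-function for characters of real representations}, Invent. Math. {\bf 20} (1973), 125--138.

\bibitem[GLR]{GLR} Gaitsgory, D., Lafforgue, V., Raskin, S., {\it Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

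\bibitem[GR]{GR} Gelbart, S., Rogawski, J., {\it $L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$}, Invent. Math. {\bf 105} (1991), 445--472.

\bibitem[HS]{HS} Halawi, H., Segal, A., {\it Poles, residues and Siegel--Weil identities of degenerate Eisenstein series on split exceptional groups of type $E_n$}, arXiv:2312.01686.

\bibitem[He]{He} Hegde, D., {\it A simple construction of the automorphic residual spectrum}, arXiv:2608.19129.

\bibitem[H]{H} Heiermann, V., {\it The value of the global intertwining operators on spherical vectors}, Proc. Amer. Math. Soc. {\bf 147} (2019), 115--124.

\bibitem[KL]{KL} Kazhdan, D., Lusztig, G., {\it Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. {\bf 87} (1987), 153--215.

\bibitem[KO1]{KO1} Kazhdan, D., Okounkov, A., {\it On the unramified Eisenstein spectrum}, arXiv:2203.03486.

\bibitem[KO2]{KO2} Kazhdan, D., Okounkov, A., {\it $L$-function genera and applications}, arXiv:2311.17747.

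\bibitem[KeS]{KeS} Keys, C. D., Shahidi, F., {\it Artin $L$-functions and normalization of intertwining operators}, Ann. Sci. \'Ecole Norm. Sup. {\bf 21} (1988), 67--89.

\bibitem[KiL]{KiL} Kiem, Y.-H., Li, J., {\it Localizing virtual cycles by cosections}, J. Amer. Math. Soc. {\bf 26} (2013), 1025--1050.

\bibitem[Ki]{Ki} Kim, H. H., {\it The residual spectrum of $G_2$}, Canad. J. Math. {\bf 48} (1996), 1245--1272.

\bibitem[KS]{KS} Kontsevich, M., Soibelman, Y., {\it Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. {\bf 5} (2011), 231--352.

\bibitem[Lo]{Lo} Lomel\'i, L., {\it The Langlands--Shahidi method over function fields}, arXiv:1507.03625.

\bibitem[M1]{M1} M\oe glin, C., {\it Orbites unipotentes et spectre discret non ramifi\'e}, Compositio Math. {\bf 77} (1991), 1--54.

\bibitem[M2]{M2} M\oe glin, C., {\it Formes automorphes de carr\'e int\'egrable non cuspidales}, Manuscripta Math. {\bf 127} (2008), 411--467.

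\bibitem[MW]{MW} M\oe glin, C., Waldspurger, J.-L., {\it Spectral decomposition and Eisenstein series}, Cambridge Tracts in Mathematics {\bf 113}, 1995.

\bibitem[OA]{OA} OpenAI, {\it Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint (2026), github.com/openai/math.

\bibitem[Sh1]{Sh1} Shahidi, F., {\it On certain $L$-functions}, Amer. J. Math. {\bf 103} (1981), 297--355.

\bibitem[Sh2]{Sh2} Shahidi, F., {\it Local coefficients as Artin factors for real groups}, Duke Math. J. {\bf 52} (1985), 973--1007.

\end{thebibliography}
\end{document}
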